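\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\rev}[1]{\overline{#1}}
\newcommand{\size}[1]{\lVert #1\rVert}
\newcommand{\homot}{\approx}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title[Linear length bounds on geodesics via alternating detours]{A short proof of linear length bounds on geodesics via alternating detours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that any two points $p,q$ of a Riemannian 2-sphere of diameter $d$ are joined by $k$ geodesics of length at most $4(k-1)d+\dist(p,q)$, and that every point is the base of $k$ non-constant geodesic loops of length at most $4kd$. This implies the bounds of H.\,Y.~Cheng, including those for generic metrics. On a closed manifold of dimension $n$, the same method gives these bounds with $2(n+1)$ in place of $4$.
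\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Introduction}

By a theorem of J.-P.~Serre \cite{Serre}, infinitely many geodesics run between any two points $p$ and $q$ of a closed Riemannian manifold $M$. A.~Schwarz showed that the length of the $k^\text{th}$ of them grows at most linearly in $k$, at a rate that depends on the metric \cite{Schwarz}. One would like to control this rate by the diameter $d$ and the dimension $n$ alone. A.~Nabutovsky and R.~Rotman obtained the quadratic bound $4nk^2d$ in general \cite{NR_Morse}. For 2-spheres they obtained the linear bounds $22kd$ for geodesics from $p$ to $q$ \cite{NR_Segments} and $20kd$ for geodesic loops \cite{NR_Loops}.

H.\,Y.~Cheng \cite[Theorem~1.1]{Cheng} lowered the bounds for 2-spheres to the following values, where ``generic'' refers to the $C^m$ topology for any $2\le m\le\infty$.
\begin{center}
\renewcommand{\arraystretch}{1.25}
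\begin{tabular}{l|c|c}
 & $k$ geodesics from $p$ to $q$ & $k$ non-constant loops\\ \hline
all metrics & $8(k-1)d+\dist(p,q)$ & $6kd$\\
generic metrics & $(7k-6-(k\bmod 2))d+\dist(p,q)$ & $(5k+(k\bmod 2))d$
\end{tabular}
\end{center}
The purpose of this paper is to prove all four bounds by one short argument, which also improves the constants.

\begin{theorem}[Main Result]\label{thm:Main}
Let $g$ be any smooth metric on $\Sp^2$, let $d$ be the diameter of $M=(\Sp^2,g)$, and let $p,q\in M$ and $k\ge1$. Then there are $k$ geodesics from $p$ to $q$ whose lengths are pairwise different and at most
\[
4(k-1)d+\dist(p,q).
\]
There are also $k$ non-constant geodesic loops based at $p$ whose lengths are pairwise different and at most $4kd$.
\end{theorem}

Since $4(k-1)\le 7(k-1)\le 7k-6-(k\bmod 2)$ and $4k\le5k$, every bound in the table follows, with no genericity assumption. As in the earlier results, different geodesics may have the same image. We do not claim that the constant $4$ is sharp.

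The method is not confined to surfaces, and a small variation gives the next theorem. It is not needed for Theorem~\ref{thm:Main}.

\begin{theorem}\label{thm:AnyDimension}
The conclusions of Theorem~\ref{thm:Main} hold on every closed connected Riemannian manifold of dimension $n\ge1$, with the bounds $2(n+1)(k-1)d+\dist(p,q)$ and $2(n+1)kd$ respectively.
\end{theorem}

To our knowledge, no bound of the form $c(n)kd$ was known for $n>2$. Linear bounds under additional geometric hypotheses are proved in \cite{BCRS}, where the problem of removing such hypotheses is recorded as open.

\subsection{Notation}
\label{sec:Notation}

Throughout, $M$ is a closed connected Riemannian manifold with diameter $d>0$ and injectivity radius $\inj(M)$, and $p,q\in M$ are possibly equal points. Paths are defined on $[0,1]$. We write $\Omega_{pq}M$ for the space of continuous paths from $p$ to $q$ with the uniform topology. Homology has rational coefficients.

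We measure a piecewise smooth path $\alpha$ by the square root of its energy,
\[
\size{\alpha}=\Big(\int_0^1|\dot\alpha(t)|^2\,dt\Big)^{1/2},
\]
and call this its \emph{size}. The size of a geodesic is its length. Following \cite[\S16]{Milnor}, the distance between two piecewise smooth paths is their uniform distance plus the $L^2$ distance between their speeds. In this metric, $\Omega^r$ denotes the space of piecewise smooth paths from $p$ to $q$ of size at most $r$.

The reverse of $\alpha$ is $\rev\alpha$, and $\alpha^t$ is the initial part $s\mapsto\alpha(ts)$. Both have size at most $\size\alpha$. In a concatenation $\alpha*\beta$ we divide the time between the two factors in proportion to their sizes, as in \cite{GoreskyHingston}. Then $*$ is associative, constant paths are units, and
\[
\size{\alpha*\beta}=\size\alpha+\size\beta .
\]
These operations are continuous in $\alpha$, $\beta$ and $t$, because affine changes of variable act continuously on $L^2$ and the energy contributed by a vanishing factor tends to zero. If $\dist(x,y)<\inj(M)$, then $[x,y]$ denotes the minimizing geodesic from $x$ to $y$. It depends continuously on $x$ and $y$.

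A \emph{family over $K$} is a continuous map from a compact metric space $K$ to the space of piecewise smooth paths. Operations on families and inequalities between their sizes are meant pointwise. We write $\alpha\homot\beta$ if $\alpha$ and $\beta$ are homotopic as maps from $K$ to the space of continuous paths, with both endpoints of each path held fixed. The division of time in a concatenation does not matter up to $\homot$, so in such statements we also use $*$ for continuous paths.

\subsection{Prior work}
\label{sec:PriorWork}

The proofs in \cite{NR_Loops,NR_Segments,Cheng} try to sweep out the sphere by short curves. When this succeeds, the Pontryagin powers of the sweep-out give short geodesics, as in \cite{Schwarz}. It cannot always succeed \cite{Liokumovich}, so one must also extract geodesics from the obstructions. In \cite{Cheng} this takes a recursion over the cut locus of an analytic metric, a study of convexity under Birkhoff's shortening process, and a limiting argument for smooth metrics. Lyusternik--Schnirelmann theory and a genericity theorem are then used in the count. G.~Chambers and R.~Rotman had earlier pointed out that monotone homotopies simplify the arguments of \cite{NR_Loops,NR_Segments}, with the bounds $14kd$ and $16kd$ \cite{ChambersRotman}.

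The work closest to ours is \cite{NR_Morse}. There Nabutovsky and Rotman assume that an interval contains no lengths of geodesic loops, and shorten a long path piece by piece with the help of minimizing geodesics to the base point. They extend this to families by induction on the skeleta of the parameter space. The resulting bound grows both with the position of the interval and with the dimension of the family, which accounts for the factor $k^2$.

We borrow from them the idea of shortening piece by piece, as well as the basic move, which appears in \cite[\S3]{NR_Lengths}: append a path to $q$, shorten, and come back. The idea of counting geodesics by bounding the gaps between their lengths also occurs in \cite{Cheng}, where the gaps are bounded in terms of a sweep-out. The covers by $n+1$ collections of disjoint small sets in Section~\ref{sec:AnyDimension} are classical in dimension theory; see \cite{Ostrand}.

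\subsection{Novel contributions}
\label{sec:Contributions}

We never construct a short sweep-out. Instead we bound the gaps directly.

\begin{definition}[Gap]
A \emph{gap} is an interval $[a,b]$, with $\dist(p,q)\le a<b$, that contains the length of no geodesic from $p$ to $q$.
\end{definition}

\begin{theorem}\label{thm:Gap}
On a Riemannian 2-sphere, every gap $[a,b]$ satisfies $b-a\le4d$.
\end{theorem}

Here is the idea, with small errors ignored. Across a gap, all paths from $p$ to $q$ of size at most $b$ can be continuously shortened to size at most $a$. Now let the endpoint of a short path travel along the loops of an arbitrarily long sweep-out. At frequent intervals, make a \emph{detour}: go to $q$, shorten, and come back. This resets the size to at most $a+d$.

The route to $q$ cannot be chosen continuously over the whole circle that parametrizes the sweep-out. It can be chosen continuously over a union of disjoint small arcs, and fading the detour out around these arcs costs at most $2d$. The new point is to \emph{alternate} between two such unions that cover the circle. Every path is then reset at least at every second step, so the costs do not accumulate. Sizes stay below $a+3d$, and the next trip to $q$ needs room only up to $a+4d$. A longer gap would therefore let us push every Pontryagin power of the sweep-out into $\Omega^a$, whose homology is finite-dimensional.

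The proof of Theorem~\ref{thm:Main} quotes only two classical results: the approximation of path spaces by broken geodesics, and the homology of the loop space of $\Sp^2$.

\subsection{Organizational structure}

Section~\ref{sec:Detours} constructs the detours and alternates them. Section~\ref{sec:Proof} deduces Theorems~\ref{thm:Gap} and~\ref{thm:Main}. Section~\ref{sec:AnyDimension} proves Theorem~\ref{thm:AnyDimension}.

\section{Shortening families of paths across a gap}
\label{sec:Detours}

In this section $M$ is arbitrary and $[a,b]$ is a gap. We first recall what Morse theory says about this situation.

\begin{lemma}\label{lem:Morse}
There is a homotopy $\Phi_t:\Omega^b\to\Omega^b$, $0\le t\le1$, such that $\Phi_0$ is the identity, $\size{\Phi_t(\gamma)}\le\size\gamma$ for all $t$ and $\gamma$, and $\Phi_1(\Omega^b)\subset\Omega^a$. Moreover, $H_*(\Omega^a)$ has finite total dimension.
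\end{lemma}

\begin{proof}
Fix $c>b$. We use \cite[Lemma~16.1 and Theorem~16.2]{Milnor}. The broken geodesics from $p$ to $q$ of size less than $c$, with breaks at a fixed and sufficiently fine set of times, form a finite-dimensional manifold $B$. The energy $E$ is smooth on $B$, and its critical points are the unbroken geodesics. For $r<c$, the set $B^r=B\cap\Omega^r$ is compact and is a deformation retract of $\Omega^r$. The deformation given there does not increase energy.

To obtain $\Phi$, follow this deformation by the negative gradient flow of $E$ on $B^b$. The compact set $\{a^2\le E\le b^2\}\subset B$ contains no critical point, so the flow carries $B^b$ into $B^a$ in finite time. Since $a^2$ is a regular value, $B^a$ is a compact manifold with boundary, which gives the last claim.
\end{proof}

The next definition describes the sets over which we can choose a short route to $q$ continuously.

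\begin{definition}[Fine set]
Let $x:K\to M$ be continuous. A set $A\subset K$ is \emph{$\epsilon$-fine for $x$} if it is a disjoint union of finitely many closed sets, each of which is sent by $x$ into an open ball of radius $\epsilon$.
\end{definition}

\begin{lemma}[Detour]\label{lem:Detour}
Let $0<\epsilon<\inj(M)$ and $D=d+\epsilon$. Let $\gamma$ be a family over $K$ of paths that start at $p$ and satisfy $\size\gamma+D\le b$. Suppose that $A\subset K$ is $\epsilon$-fine for the map $x:K\to M$ that records their terminal points. Then there is a family $\hat\gamma\homot\gamma$ such that
\[
\size{\hat\gamma}\le\size\gamma+2D\ \text{ on }K,
\qquad
\size{\hat\gamma}\le a+D\ \text{ on }A .
\]
\end{lemma}

\begin{proof}
We may assume that $A$ is not empty. For small $\delta>0$, the closed $\delta$-neighborhoods $U_j$ of the pieces of $A$ are still disjoint, and $x$ still sends each $U_j$ into an open ball of radius $\epsilon$. Let $c_j$ be the center of this ball and let $\tau_j$ be a minimizing geodesic from $c_j$ to $q$. Setting $\alpha=[x,c_j]*\tau_j$ on $U_j$ defines a family over $U=\bigcup_jU_j$ of paths from $x$ to $q$ with $\size\alpha\le D$. In particular, $\gamma*\alpha$ lies in $\Omega^b$. Over $U$ define
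\[
h_t=
\begin{cases}
\gamma*\alpha^t*\rev{\alpha^t}, & 0\le t\le1,\\[2pt]
\Phi_{t-1}(\gamma*\alpha)*\rev\alpha, & 1\le t\le2.
\end{cases}
\]
This homotopy fixes endpoints and starts at $h_0=\gamma$. By Lemma~\ref{lem:Morse}, we have $\size{h_t}\le\size\gamma+2D$ for all $t$, and $\size{h_2}\le a+D$.

Let $\phi(z)=\max\{0,\,1-\dist(z,A)/\delta\}$ for $z\in K$. Put $\hat\gamma=h_{2\phi}$ on $U$ and $\hat\gamma=\gamma$ on $\{\phi=0\}$. These two closed sets cover $K$ and the definitions agree on their intersection, so $\hat\gamma$ is continuous. It satisfies both bounds, because $\phi=1$ on $A$. Replacing $\phi$ by $\theta\phi$ for $0\le\theta\le1$ shows that $\hat\gamma\homot\gamma$.
\end{proof}

We will feed long paths into this lemma in small steps. Let $z\mapsto\lambda_z$ be a continuous map from a compact metric space to the space of continuous paths, and let $0<\epsilon<\inj(M)$. For all large $N$, every arc $\lambda_z([\frac{i-1}N,\frac iN])$ has diameter less than $\epsilon$. Put $x_i(z)=\lambda_z(i/N)$ and $e_i=[x_{i-1},x_i]$. Straightening each arc in normal coordinates about its initial point shows that
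\begin{equation}\label{eq:Steps}
\lambda\homot e_1*\dots*e_N,\qquad \size{e_i}<\epsilon .
\end{equation}

\begin{proposition}[Alternating detours]\label{prop:Alternate}
Suppose that $b-a>4d$. Let $\gamma:K\to\Omega^a$ be a family and let $\lambda:\Sp^1\to\Omega_{qq}M$ be continuous. Then the map $\gamma*\lambda:K\times\Sp^1\to\Omega_{pq}M$ is homotopic to a family in $\Omega^a$.
\end{proposition}

\begin{proof}
Choose $0<\epsilon<\inj(M)$ so that $D=d+\epsilon$ satisfies $a+4D+2\epsilon\le b$. Subdivide $\lambda$ as in \eqref{eq:Steps}. Cut $\Sp^1$ into an even number of closed arcs, so short that each of $x_0,\dots,x_N$ sends each arc into an open ball of radius $\epsilon$. Number the arcs in cyclic order. Let $J_0$ be the union of the even-numbered arcs and $J_1$ the union of the odd-numbered ones, and put
\[
A_i=K\times J_{i\bmod2}.
\]
Regard $\gamma$, $x_i$ and $e_i$ as defined on $K\times\Sp^1$. Then $A_i$ is $\epsilon$-fine for $x_i$, and $A_{i-1}\cup A_i=K\times\Sp^1$.

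We construct families $\gamma_i\homot\gamma*e_1*\dots*e_i$ over $K\times\Sp^1$, for $0\le i\le N$, such that
\begin{equation}\label{eq:Invariant}
\size{\gamma_i}\le a+D\ \text{ on }A_i,
\qquad
\size{\gamma_i}\le a+3D+\epsilon\ \text{ everywhere.}
\end{equation}
Start with $\gamma_0=\gamma$. Given $\gamma_{i-1}$, the paths $\gamma_{i-1}*e_i$ end at $x_i$ and satisfy
\[
\size{\gamma_{i-1}*e_i}+D\le a+4D+2\epsilon\le b .
\]
So Lemma~\ref{lem:Detour} applies to this family and the set $A_i$. Call the result $\gamma_i$. On $A_i$ we have $\size{\gamma_i}\le a+D$. Every other point lies in $A_{i-1}$, and there
\[
\size{\gamma_i}\le\size{\gamma_{i-1}}+\epsilon+2D\le a+3D+\epsilon .
\]
This proves \eqref{eq:Invariant}.

Finally, $x_N=q$, so $\gamma_N$ is a family in $\Omega^b$. Hence $\Phi_1(\gamma_N)$ is a family in $\Omega^a$, and $\Phi_1(\gamma_N)\homot\gamma_N\homot\gamma*\lambda$.
\end{proof}

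\section{Pontryagin Powers and the Proof of Theorem~\ref{thm:Main}}
\label{sec:Proof}

Let $M$ be a Riemannian 2-sphere. Identify $M$ with the reduced suspension of $\Sp^1$, with base point $q$, and let $\lambda:\Sp^1\to\Omega_{qq}M$ send $s$ to the suspension loop $\lambda_s$ through $s$. The theorem of Bott and Samelson states that the Pontryagin algebra $H_*(\Omega_{qq}M)$ is the tensor algebra on the class $u=\lambda_*[\Sp^1]$; see \cite{BottSamelson} or \cite[Proposition~3C.8 and Theorem~4J.1]{Hatcher}. In particular, $u^j\ne0$ for all $j$. This statement does not involve the metric.

\begin{proof}[Proof of Theorem~\ref{thm:Gap}]
Suppose that $[a,b]$ is a gap with $b-a>4d$. Let $\tau\in\Omega^a$ be a minimizing geodesic from $p$ to $q$, and define
\[
F_j:(\Sp^1)^j\to\Omega_{pq}M,\qquad
F_j(s_1,\dots,s_j)=\tau*\lambda_{s_1}*\dots*\lambda_{s_j}.
\]
By Proposition~\ref{prop:Alternate} and induction on $j$, starting from $F_0=\tau$, each $F_j$ is homotopic to a family in $\Omega^a$. Concatenation with $\tau$ is a homotopy equivalence $\Omega_{qq}M\to\Omega_{pq}M$, and $F_j$ sends the fundamental class of the torus to the image of $u^j$ under this equivalence. That image is nonzero. Therefore $H_j(\Omega^a)\ne0$ for every $j$, contrary to Lemma~\ref{lem:Morse}.
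\end{proof}

It remains to count. The next lemma holds for any $M$.

\begin{lemma}\label{lem:Count}
Let $C>0$, and suppose that every gap $[a,b]$ satisfies $b-a\le C$. Then there are geodesics from $p$ to $q$ of lengths $\ell_1<\ell_2<\cdots$ with $\ell_k\le(k-1)C+\dist(p,q)$ for all $k$.
\end{lemma}

\begin{proof}
The set of lengths $S=\{|v| : v\in T_pM,\ \exp_p(v)=q\}$ is closed and contains $\ell_1=\dist(p,q)$. Suppose that $\ell_k\in S$ has been chosen. If $S$ missed $(\ell_k,\ell_k+C]$, then it would also miss $(\ell_k,\ell_k+C+2\delta]$ for some $\delta>0$, and $[\ell_k+\delta,\ell_k+C+2\delta]$ would be a gap longer than $C$. So we can choose $\ell_{k+1}\in S\cap(\ell_k,\ell_k+C]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
By Theorem~\ref{thm:Gap}, Lemma~\ref{lem:Count} applies with $C=4d$. This gives the first claim. For the second, take $q=p$. Then $0=\ell_1<\ell_2<\dots<\ell_{k+1}\le4kd$, so $\ell_2,\dots,\ell_{k+1}$ are the lengths of $k$ non-constant geodesic loops based at $p$.
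\end{proof}

\section{Higher Dimensions and the Proof of Theorem~\ref{thm:AnyDimension}}
\label{sec:AnyDimension}

Now let $M$ have dimension $n$. Instead of alternating between two sets that cover a circle, we cycle through $n+1$ sets that cover $M$. This lets us shorten every compact set of paths.

\begin{proposition}\label{prop:Cycle}
Let $[a,b]$ be a gap with $b-a>2(n+1)d$. Then every continuous map $\lambda$ from a compact metric space $K$ to $\Omega_{pq}M$ is homotopic to a family in $\Omega^a$.
\end{proposition}

\begin{proof}
Choose $0<\epsilon<\inj(M)$ so that $D=d+\epsilon$ satisfies $a+(n+1)(2D+\epsilon)\le b$. Take a fine triangulation of $M$. For $0\le j\le n$, let $V_j$ be the union of the closed stars, in the second barycentric subdivision, of the barycenters of the $j$-simplices. The sets $V_0,\dots,V_n$ cover $M$, and the stars that make up any one $V_j$ are disjoint. If the triangulation is fine enough and $\eta>0$ is small enough, then the closed $\eta$-neighborhood $W_j$ of each $V_j$ is $\epsilon$-fine for the identity map of $M$.

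Subdivide $\lambda$ as in \eqref{eq:Steps}, with $N$ so large that $\dist(x_i,x_{i'})<\eta$ whenever $|i-i'|\le n$. Put $A_0=K$ and
\[
A_i=x_i^{-1}\big(W_{i\bmod(n+1)}\big)\qquad(1\le i\le N).
\]
For $i\ge1$, the set $A_i$ is $\epsilon$-fine for $x_i$. For $z\in K$, let $r_i(z)$ be the least $r\ge0$ such that $z\in A_{i-r}$. We claim that $r_i(z)\le n$. This is clear if $i\le n$. Otherwise, choose $j$ with $x_i(z)\in V_j$, and choose $i'\in\{i-n,\dots,i\}$ congruent to $j$ modulo $n+1$. Then $x_{i'}(z)\in W_j$, so $z\in A_{i'}$, which proves the claim.

Let $\gamma_0$ be the constant path at $p$. For $i\ge1$, let $\gamma_i$ be the result of applying Lemma~\ref{lem:Detour} to $\gamma_{i-1}*e_i$ and $A_i$. We check by induction that this is allowed and that
\begin{equation}\label{eq:InvariantN}
\size{\gamma_i}\le a+D+r_i\,(2D+\epsilon).
\end{equation}
The case $i=0$ is clear. The bound for $\gamma_{i-1}$ gives
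\[
\size{\gamma_{i-1}*e_i}+D\le a+(n+1)(2D+\epsilon)\le b,
\]
so the lemma applies. On $A_i$ it gives $\size{\gamma_i}\le a+D$. Elsewhere $r_i=r_{i-1}+1$ and $\size{\gamma_i}\le\size{\gamma_{i-1}}+\epsilon+2D$. This proves \eqref{eq:InvariantN}. Thus $\gamma_N\homot\lambda$ is a family in $\Omega^b$, and $\Phi_1(\gamma_N)$ is the required family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AnyDimension}]
Suppose that there is a gap $[a,b]$ with $b-a>2(n+1)d$. Every homology class of $\Omega_{pq}M$ is carried by a compact subset, so Proposition~\ref{prop:Cycle} shows that $H_*(\Omega^a)\to H_*(\Omega_{pq}M)$ is onto. By Lemma~\ref{lem:Morse}, $H_*(\Omega_{pq}M)$ has finite total dimension.

In particular, $\Omega_{pq}M$ has finitely many path components, so $\pi_1(M)$ is finite and the universal cover $\widetilde M$ is closed. Each component is homotopy equivalent to the loop space of $\widetilde M$. But Serre proved that the loop space of a closed simply connected manifold of positive dimension has nonzero rational homology in infinitely many degrees \cite[Chapter~IV]{Serre}. This is a contradiction.

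Hence Lemma~\ref{lem:Count} applies with $C=2(n+1)d$, and both bounds follow as in the proof of Theorem~\ref{thm:Main}.
\end{proof}

\end{document}
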